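# IRREDUCIBLE SYMPLECTIC VARIETIES FROM COVERINGS OF MODULI SPACES ON K3 SURFACES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every integer $b$ with $6\le b\le 22$ is the second Betti number, in infinitely many dimensions, of a $\mathbb Q$-factorial terminal irreducible symplectic variety with simply connected smooth locus. The varieties compactify the universal coverings of certain open subsets of moduli spaces of sheaves on K3 surfaces. For $b=22$ a Fourier-Mukai transform identifies the open subset, up to codimension two, with a moduli space of $SU(2)$-instantons, whose fundamental group we determine.

## 1. Introduction and preliminaries

The Beauville-Bogomolov decomposition holds for complex projective varieties with canonical singularities and trivial canonical class. Such a variety has a quasi-étale covering which is a product of an abelian variety, Calabi-Yau varieties and irreducible symplectic varieties [10, Theorem 1.5]. A variety of this kind is *irreducible symplectic* if its smooth locus carries a symplectic form which generates the algebra of reflexive forms on every quasi-étale covering. The closest analogues of hyperkähler manifolds are those which are $\mathbb Q$-factorial and terminal and have simply connected smooth locus. A basic problem is to find which second Betti numbers they can have in dimension greater than two.

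The known smooth examples have $b_2=7,8,23,24$, and the singular moduli spaces of sheaves on K3 and abelian surfaces give no further value [12, 18, 19]. Terminalizations of finite quotients, studied by Fujiki, by Menet [14] and by Bertini, Grossi, Mauri and Mazzon [2], give in addition $4,5,6,10,11,14,16$. As far as we know, no example has been found with $b_2=9,12,13,15$, or with $17\le b_2\le 22$; these gaps are discussed for fourfolds in [2]. The condition on the singularities is essential, since one can lower $b_2$ by contracting divisors (cf. [9]).

In this paper we fill all these gaps.

**Theorem 1.** *Let $6\le b\le 22$. For infinitely many $g$ there is a projective irreducible symplectic variety $X$ of dimension $2g$, with $\mathbb Q$-factorial terminal singularities and simply connected smooth locus, such that $b_2(X)=b$.*

Thus every integer from $4$ to $24$ occurs. We start from a compactified Jacobian of a linear system of hyperelliptic curves on a K3 surface, remove one component from each divisor of reducible fibres, and pass to the universal covering. We compactify the latter by a relative minimal model program, a method used for Lagrangian fibrations by Saccà [20]. The closest precedent for the covering is the double covering of O'Grady's singular sixfold found by Mongardi, Rapagnetta and Saccà [15], which is birational to a manifold of known type.

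The value $b=22$ comes from stable bundles. Let $S$ be an elliptic K3 surface of Picard number two, with section $\sigma$ and fibre $f$. Let $M_k$ be the moduli space of rank-two bundles with $c_1=0$ and $c_2=k$ which are $\mu$-stable with respect to $\sigma+mf$, where $m\ge k$. By Donaldson's theorem this is the moduli space of irreducible $SU(2)$-instantons of charge $k$.

**Theorem 2.** *Let $k\ge5$. Then $M_k$ is simply connected if $k$ is odd, while $\pi_1(M_k)=\mathbb Z/2$ if $k$ is even.*

**Theorem 3.** *Let $k\ge 6$ be even. The universal covering of $M_k$ is isomorphic in codimension one to a projective irreducible symplectic variety $X_k$ of dimension $4k-6$, which is $\mathbb Q$-factorial and terminal and has simply connected smooth locus. If $k\ge8$, then $b_2(X_k)=22$.*

This double covering is the orientation covering of the real Dirac index bundle, familiar on the space of all connections (cf. [7]). The description of $M_k$ by spectral curves goes back to Friedman [8].

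We shall use the following terminology. All varieties are complex. An open subset is *big* if its complement has codimension at least two. Given a fibration, a divisor is *vertical* if it does not dominate the base. A *meridian* of a prime divisor is a small loop around it at a general point.

## 2. Moduli spaces of sheaves on hyperelliptic curves

### 2.1. Assumptions on the branch curve

Let $F$ be a Hirzebruch surface with fibre class $\varphi$. We make the following assumption throughout.

**A1.** *We are given a curve $\Gamma=\sum\Gamma_a\in|-2K_F|$, with smooth components, whose only singularities are $j\ge 0$ nodes $n_1,\dots,n_j$, and a very ample class $\ell$ with $\ell\cdot\varphi=1$.*

Let $q\colon S\to F$ be the minimal resolution of the double covering branched along $\Gamma$; it is a K3 surface. We denote by $E_i$ the exceptional curve over $n_i$, and by $\sigma_a$ the curve in $S$ mapping isomorphically to $\Gamma_a$. We set $f=q^*\varphi$. The curves $C\in|q^*\ell|$ have arithmetic genus $g=\ell^2+1$. Since $\dim|\ell|=g$, we have
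$$P:=|q^*\ell|=q^*|\ell|\simeq\mathbb P^g .$$

A sum $\Theta$ of distinct components of $\Gamma$ will be called *even* if $\Theta\cdot\ell$ is even. Two more assumptions will be used when indicated.

**A2.** *The curve $\Gamma$ is connected. For every node there is an even $\Theta$ containing exactly one of its two branches. Moreover there is an even $\Theta$ with $\Theta\cdot\varphi$ odd.*

**A3.** *Every component $\Gamma_a$ which is not a fibre satisfies $\Gamma_a\cdot\ell\ge4$ and $\Gamma_a\cdot\varphi\le3$.*

By the *instanton case* we mean the following one. The surface $S$ is as in Theorem 2, and $q\colon S\to\mathbb F_4$ is the quotient by fibrewise inversion. Then $\Gamma$ is the disjoint union of the negative section $s$ and a smooth irreducible trisection, so that $j=0$. We take $\ell=s+k\varphi$ with $k\ge5$. The two components of $\Gamma$ have degrees $k-4$ and $3k$ with respect to $\ell$, and $q^*\ell=2\sigma+kf$.

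### 2.2. The linear system

We embed $F$ by $|\ell|$. The divisorial components of the discriminant in $P$ are:

- the dual varieties of the $\Gamma_a$ of degree at least two;
- the dual variety $\Delta_0$ of $F$;
- the hyperplanes $\Delta_1,\dots,\Delta_j$ dual to the nodes.

They are distinct by biduality. Hence there is a big open subset $P^\circ\subset P$, in which the discriminant is smooth, whose members are of the following kinds.

(a) A smooth double covering of $\mathbb P^1$ with $2g+2$ branch points.

(b) An irreducible curve with one node, lying over a hyperplane section simply tangent to some $\Gamma_a$.

(c) Over $\Delta_i$, a union $C'\cup E_i$ of two smooth irreducible curves meeting transversally at two points. For $i=0$ the hyperplane section contains a fibre of $F$, and $E_0$ denotes its preimage, a smooth curve of class $f$.

The branch set of a curve of kind (a) is partitioned into *blocks*, one for each $\Gamma_a$. Recall that $H_1(C,\mathbb Z/2)=\operatorname{Jac}(C)[2]$ is the group of subsets of even cardinality of the branch set, modulo taking complements. A simple loop in $\mathbb P^1$ enclosing such a subset $T$ lifts to a cycle of class $T$.

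**Lemma 1.** *A class in $H_1(C,\mathbb Z/2)$ is monodromy invariant if and only if it is a union of blocks. If A3 holds, no vanishing cycle of a curve of kind (b) or (c) is invariant modulo $2$.*

*Proof.* Unions of blocks are clearly invariant. By the uniform position theorem the monodromy induces the full symmetric group on each block. A loop around the dual variety of $\Gamma_a$ transposes two points of its block and fixes all other branch points. By conjugation, every transposition within a block occurs. Since there are more than two branch points, a transposition cannot map a subset to its complement. This proves the first claim.

In case (b), and in case (c) with $i\geq1$, the vanishing cycle is represented by the set $T$ of the two colliding branch points. For $i=0$ it is represented by the set $T$ of the four branch points which tend to the fibre. In case (c) the two nodes give the same class up to sign. In every case $T$ meets the block of a component which is not a fibre, and by A3 it does not contain that block. ∎

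### 2.3. The moduli space and its vertical divisors

Let $v=(0,q^*\ell,\chi)$, where $\chi=-2$ in the instanton case and $\chi=1$ otherwise. Then $v$ is primitive, except in the instanton case with $k$ even, where $v=2v_0$ with $v_0$ primitive and $v_0^2=k-2\ge4$. We fix a $v$-generic polarization $H$. Let $N$ be the moduli space of semistable sheaves with Mukai vector $v$, and $p\colon N\to P$ the support morphism. We recall the following results.

**Proposition 1.** *$N$ is a locally factorial, terminal, projective irreducible symplectic variety of dimension $2g$, with $b_2(N)=23$. Its smooth locus is the stable locus, and is simply connected. All fibres of $p$ have dimension $g$.* ∎

For primitive $v$ the variety $N$ is a smooth deformation of a Hilbert scheme of points [21], and the last claim is proved in [13]. For $v=2v_0$ see [12, 18, 19], and [22] for the last claim.

Let $N^\circ=p^{-1}(P^\circ)$, a big open subset of $N$. The morphism $p$ is smooth at the points corresponding to line bundles. Over a curve of kind (a) or (b) the fibre is the compactified Jacobian, which is integral.

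Let now $L$ be a torsion-free sheaf of rank one on a curve $C=C'\cup E_i$ of kind (c). We denote by $a(L)$ the Euler characteristic of its largest subsheaf supported on $E_i$, and by $b(L)$ that of $L|_{E_i}$ modulo torsion. Then $b(L)-a(L)$ is the number of nodes at which $L$ is invertible. The number
$$t=\chi\,\frac{H\cdot E_i}{H\cdot C}$$
satisfies $0<|t|<1$. Hence a sheaf $L$ with $\chi(L)=\chi$ is semistable if and only if it is stable, and this happens if and only if
$$a(L)<t<b(L).\tag{1}$$
In particular $N^\circ$ is smooth, and it is simply connected by Proposition 1.

By (1), for a stable line bundle $b(L)$ takes two consecutive values, so the fibre has two components. We recall their standard description (cf. [17]). One consists of the nonsplit extensions
$$0\to A'\to L\to A\to0,\tag{2}$$
where $A'$ and $A$ are line bundles of fixed degrees on $C'$ and $E_i$. The other consists of the analogous extensions with $C'$ and $E_i$ interchanged. Both are $\mathbb P^1$-bundles over a product of Picard varieties, and they cross transversally along two sections. At a crossing point an equation of $\Delta_i$ pulls back to a product of two local coordinates on $N^\circ$.

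Therefore
$$p^*\Delta_i=D_i+D_i',\qquad i=0,\dots,j,$$
with $D_i$ and $D_i'$ prime. A line $R_i$ of the ruling of $D_i$ meets $D_i'$ twice, so that
$$D_i\cdot R_i=-2,\qquad D_{i'}\cdot R_i=0\quad(i'\ne i).\tag{3}$$
For the moment either component may be called $D_i$. Every other vertical prime divisor of $N^\circ$ is the pullback of a prime divisor of $P^\circ$. We set
$$M=N^\circ\smallsetminus(D_0\cup\dots\cup D_j).$$

## 3. The universal covering and its compactification

In this section we construct the variety $X$ from $M$, under the hypothesis that the meridians of the $D_i$ are nontrivial. This hypothesis will be verified in Section 4.

### 3.1. The fundamental group

**Proposition 2.** *The group $G=\pi_1(M)$ is an elementary abelian $2$-group, generated by the meridians $\gamma_0,\dots,\gamma_j$ of the $D_i$. The fundamental group of a general fibre of $p$ surjects onto $G$. The characters of $G$ are thereby identified with monodromy invariant classes in $H_1(C,\mathbb Z/2)$.*

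*Proof.* We use the following result of Nori [16, Lemma 1.5]. Let $U\to B$ be a dominant morphism of smooth connected varieties with connected general fibre $J$. If every fibre over a big open subset of $B$ has a point where the morphism is smooth, then
$$\pi_1(J)\to\pi_1(U)\to\pi_1(B)\to1$$
is exact.

This applies to $M\to P$. Hence $G$ is a quotient of $\pi_1(J)=H^1(C,\mathbb Z)$, and in particular it is abelian. Monodromy acts by conjugation in $G$, so the quotient map is monodromy invariant.

Since $N^\circ$ is simply connected, we have an exact sequence
$$H_2(N^\circ,\mathbb Z)\to\bigoplus_{i=0}^j\mathbb Z\gamma_i\to H_1(M,\mathbb Z)=G\to0,$$
where the first map is given by intersection with the $D_i$. By (3) we have $2\gamma_i=0$. So a character of $G$ is an invariant homomorphism $H^1(C,\mathbb Z)\to\mathbb Z/2$. ∎

We denote by $\widetilde M\to M$ the universal covering. The general fibre of $\widetilde M\to P$ is a connected étale covering of a Jacobian, hence an abelian variety on which $G$ acts by translations.

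### 3.2. The symplectic compactification

We need a result of Birkar [3, Theorem 1.8], which we state in the form required here.

**Proposition 3.** *Let $Y\to P$ be a surjective morphism with connected fibres from a smooth projective variety, and let $K_Y\sim Z$ with $Z$ effective and vertical. Assume that every prime divisor of $P$ is dominated by a prime divisor of $Y$ not contained in $Z$. Then a $K_Y$-minimal model program over $P$ with scaling of an ample divisor terminates, and contracts all the components of $Z$.* ∎

**Proposition 4.** *Assume that $\gamma_i\neq0$ for every $i$. Then $\widetilde M$ is a big open subset of a projective irreducible symplectic variety $X$, which is $\mathbb Q$-factorial and terminal and has simply connected smooth locus. The map $\widetilde M\to P$ extends to a morphism $X\to P$.*

*Proof.* Let $Y$ be a projective resolution of the normalization of $N$ in $\widetilde M$, chosen to be an isomorphism over $\widetilde M$. The symplectic form of $N$ pulls back to a holomorphic form $\omega$ on $Y$. Let $Z$ be the divisor of $\omega^g$. It is effective and disjoint from $\widetilde M$.

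We claim that $Z$ contains every prime divisor $W\subset Y\smallsetminus\widetilde M$. The valuation of $W$ restricts to a divisorial valuation of $\mathbb C(N)$. If $d$ is its discrepancy and $r$ the ramification index, the multiplicity of $W$ in $Z$ is $r(d+1)-1$. If the valuation is exceptional over $N$, then $d>0$ because $N$ is terminal. Otherwise it is that of some $D_i$, because $N^\circ$ is big, and then $r=2$ since $\gamma_i\ne0$. This proves the claim.

The divisor $Z$ is vertical, and $\widetilde M$ surjects onto $P^\circ$. Thus Proposition 3 applies, and yields a $\mathbb Q$-factorial terminal projective variety $X$ over $P$. All the curves contracted or flipped in the program lie in the transforms of $Z$, so $\widetilde M$ is an open subset of $X$. By the claim it is big. It follows that $\omega$ extends to a symplectic form on $X_{\rm reg}$, that $K_X\sim0$, and that
$$\pi_1(X_{\rm reg})=\pi_1(\widetilde M)=1.$$

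In particular $X$ has no nontrivial connected quasi-étale covering. By the decomposition theorem it is a product of Calabi-Yau and irreducible symplectic varieties.

Suppose that $X=X_1\times X_2$ with both factors of positive dimension. Both are simply connected, so the pullback of $\mathcal O_P(1)$ has the form $L_1\boxtimes L_2$, with $L_1$ and $L_2$ globally generated. As $X\to P$ has connected fibres, it is a product of two morphisms $X_1\to B_1$ and $X_2\to B_2$ with $B_1\times B_2=\mathbb P^g$. One of $B_1$, $B_2$ is then a point. Hence $X_1$ or $X_2$ is a direct factor of the general fibre, which is impossible for an abelian variety.

So there is only one factor. Since it carries a symplectic form, it is irreducible symplectic. ∎

### 3.3. The second Betti number

**Lemma 2.** *If A3 holds, every vertical prime divisor of $\widetilde M$ is $G$-invariant.*

*Proof.* Let $\Delta\subset P^\circ$ be a prime divisor. Its preimage in $M$ is irreducible, and we must prove the same for its preimage in $\widetilde M$.

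Let $C_0$ be a general member of $\Delta$, and let $J_0\subset M$ be the set of line bundles in the fibre over $C_0$. This is a torsor under the connected group $\operatorname{Pic}^0(C_0)$. It is enough to show that $\pi_1(J_0)\to G$ is surjective. This is clear if $C_0$ is smooth.

Otherwise, let $C$ be a nearby smooth curve, with vanishing cycle $\delta$. The class $\delta$ is primitive, since no node disconnects $C_0$. Loops in $J_0$ can be moved to the fibre over $C$, and the resulting map is the specialization
$$\pi_1(J_0)=H^1(C_0,\mathbb Z)\to H^1(C,\mathbb Z).$$
Its image is the annihilator of $\delta$. A nontrivial character of $G$ vanishing on this image must therefore equal $\delta$ modulo $2$. By Proposition 2 this class would be monodromy invariant, contrary to Lemma 1. ∎

**Proposition 5.** *Under the hypothesis of Proposition 4, if A3 holds, then $b_2(X)=22-j$.*

*Proof.* Let $W$ be a divisor on $\widetilde M$, and let $\tau\in G$. On the geometric generic fibre $\tau$ is the translation by a point of order at most two. By the theorem of the square, $2(\tau W-W)$ is linearly trivial on that fibre, and hence on the generic fibre. So
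$$2(\tau W-W)\sim V$$
with $V$ vertical. By Lemma 2 we have $\tau V=V$, whereas $\tau$ changes the sign of the left-hand side. Thus $4(\tau W-W)\sim0$.

Therefore $G$ acts trivially on $\operatorname{Pic}(\widetilde M)_{\mathbb Q}$, and this space equals $\operatorname{Pic}(M)_{\mathbb Q}$. The classes of the $D_i$ are independent by (3). Since $X$ and $N$ are $\mathbb Q$-factorial and have irregularity zero, their Picard numbers satisfy
$$\rho(X)=\rho(N)-(j+1).$$

For a projective variety with rational singularities, $b_2-\rho$ is the dimension of the smallest rational Hodge substructure containing $H^{2,0}$ in the second cohomology of a resolution. Both $X$ and $N$ have $h^{2,0}=1$. So pullback by the generically finite map $X\dashrightarrow N$ identifies these substructures, and
$$b_2(X)=b_2(N)-(j+1)=22-j.\qquad∎$$

## 4. Existence of the coverings

### 4.1. Determinant line bundles

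Let $\Theta=\sum_{a\in I}\Gamma_a$ be even, and set
$$c_\Theta=\sum_{a\in I}\sigma_a-\tfrac12(\Theta\cdot\ell)\,f .$$
Then $c_\Theta\cdot q^*\ell=0$. So, for a class $u\in K(S)$ of rank zero with $c_1(u)=c_\Theta$, scalar automorphisms of $L$ act trivially on $\det R\Gamma(L\otimes^{\mathbf L}u)$. These lines form a line bundle $\lambda_\Theta$ on $N^\circ$ [11, §8.1].

On a smooth $C\in P$, the divisor $c_\Theta|_C$ is the $2$-torsion point given by the blocks of $\Theta$. Under the autoduality of the Jacobian, this point is the restriction of $\lambda_\Theta$ to the fibre over $C$, whatever the choice of $u$.

**Proposition 6.** *If A2 holds, the components $D_i$ can be chosen so that $\gamma_i\ne0$ for every $i$.*

*Proof.* We start from any choice. The bundle $\lambda_\Theta^2$ is trivial on the smooth fibres, so it is associated with a vertical divisor. Writing $h=p^*\mathcal O_P(1)$, we have in $\operatorname{Pic}(N^\circ)$
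$$2\lambda_\Theta=\sum_{i=0}^j a_iD_i+mh.\tag{4}$$

The universal family of the extensions (2) over $R_i$ has subsheaf $A'\boxtimes\mathcal O(1)$ and quotient $A\boxtimes\mathcal O$. Hence $\lambda_\Theta\cdot R_i=c_\Theta\cdot C'=-c_\Theta\cdot E_i$; for the other component the sign is reversed. By (3) we obtain
$$a_i\equiv\varepsilon_i(\Theta):=c_\Theta\cdot E_i\pmod 2 .$$
Here $\varepsilon_0(\Theta)=\Theta\cdot\varphi$, while for $i\ge1$ the number $\varepsilon_i(\Theta)$ counts the branches of $\Theta$ at $n_i$.

The vectors $\varepsilon(\Theta)$, with $\Theta$ even, form a subspace $\mathcal E\subset(\mathbb Z/2)^{j+1}$. If $\varepsilon_1,\dots,\varepsilon_j$ all vanish modulo $2$, the connectedness of $\Gamma$ forces $\Theta=0$ or $\Theta=\Gamma$, and then $\varepsilon_0$ vanishes too. So every linear form on $\mathcal E$ is a combination of $\varepsilon_1,\dots,\varepsilon_j$.

We wish to make $\sum\varepsilon_iD_i$ divisible by two for every $\varepsilon\in\mathcal E$. If $h$ is divisible by two, this follows from (4). Otherwise (4) defines a linear form $m$ on $\mathcal E$ such that
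$$\sum\varepsilon_iD_i\equiv m(\varepsilon)\,h \pmod{2\operatorname{Pic}(N^\circ)}.$$
Write $m=\sum_{i\in K}\varepsilon_i$ with $K\subset\{1,\dots,j\}$. For $i\ge 1$ we have $D_i'=h-D_i$, since $\Delta_i$ is a hyperplane. Interchanging $D_i$ and $D_i'$ for $i\in K$ gives the required divisibility.

Thus every nonzero $\varepsilon\in\mathcal E$ defines a double covering of $N^\circ$ branched exactly along $\sum\varepsilon_iD_i$. By A2, each $D_i$ occurs in one of these branch divisors. ∎

### 4.2. Fourier-Mukai transform of instantons

We turn to the instanton case. Here $\Gamma$ is disconnected and there is no hyperplane $\Delta_i$ with which to correct the parity in (4). The covering will come instead from Serre duality for rank-two bundles.

The normalized relative Poincaré sheaf on $S\times_{\mathbb P^1}S$ defines an autoequivalence $\Phi$ of the derived category of $S$, compatible with restriction to the fibres [1, 4]. It satisfies
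$$\Phi(\mathcal O_x)=\mathcal P_x,\qquad \Phi(\mathcal P_x)=\mathcal O_{-x}[-1],\qquad \Phi(\mathcal O_S)=\mathcal O_\sigma(-2)[-1],\tag{5}$$
where $\mathcal P_x$, for $x\in S$, runs over the torsion-free sheaves of rank one and degree zero on the fibres. A bundle $\mathcal F\in M_k$ has numerical class $2[\mathcal O_S]-k[\mathcal O_x]$. So $\Phi(\mathcal F)[1]$ has Mukai vector $(0,2\sigma+kf,-2)=v$.

In (1) we now have $-1<t<0$. Thus the stable line bundles on a curve of kind (c) have degree $0$ or $1$ on $E_0$. We let $D_0$ be the component where the degree is $0$.

**Proposition 7.** *The functor $L\mapsto\Phi^{-1}(L)[-1]$ identifies $M$ with a big open subset of $M_k$.*

*Proof.* We first compare stability with stability on the generic fibre. Let $\mathcal F$ be a rank-two bundle with $c_1=0$ and $c_2=k$, and let $\xi=\alpha\sigma+\beta f$ be the class of a saturated line subsheaf. Then $\xi^2=2\alpha(\beta-\alpha)\ge-k$. Since $m\ge k$, for $\alpha\ne0$ the degree
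$$\xi\cdot(\sigma+mf)=\alpha(m-2)+\beta$$
has the sign of $\alpha$. So a $\mu$-stable bundle is semistable on the generic fibre, and a bundle which is stable on the generic fibre, over the field $\mathbb C(\mathbb P^1)$, is $\mu$-stable.

Let $\mathcal F\in M_k$ and $L=\Phi(\mathcal F)[1]$. By (5),
$$\operatorname{Ext}^i(L,\mathcal O_{-x})=H^i(S,\mathcal F^*\otimes\mathcal P_x).$$
These groups vanish for $i\ne0,1$, and they all vanish for general $x$. Hence $L$ is represented by a generically exact two-term complex of vector bundles, and so it is a pure sheaf of dimension one. Taking its determinantal support defines a morphism $M_k\to P$.

Conversely, let $L$ be a pure sheaf with Mukai vector $v$ and support $C\in P^\circ$, and set $\mathcal F=\Phi^{-1}(L)[-1]$. We have
$$\operatorname{Ext}^i(\mathcal F,\mathcal O_x)=\operatorname{Ext}^{i+1}(L,\mathcal P_x).$$
By Serre duality, $\mathcal F$ is a vector bundle if and only if
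$$\operatorname{Hom}(L,\mathcal P_x)=\operatorname{Hom}(\mathcal P_x,L)=0\quad\text{for all }x .$$
This always holds if $C$ is irreducible. If $C$ is of kind (c), it means that $b(L)\ge1$ and $a(L)\le-1$, that is, that $L$ is invertible of degree one on $E_0$. Thus $\mathcal F$ is a vector bundle exactly when $L\in M$.

In that case $\mathcal F$ is semistable on the generic fibre, being the transform of a sheaf of length two. A line subbundle of degree zero there would give a section of $S$ contained in $C$, and there is none. So $\mathcal F$ is $\mu$-stable. Since $\Phi$ works in families, it identifies $M$ with the preimage of $P^\circ$ in $M_k$.

Finally, $M_k$ is irreducible [12, 21]. It carries Mukai's symplectic form $\omega$, which $\Phi$ preserves up to a constant. Along a prime divisor of $M_k$ the form $\omega^g$ has order zero. As $N$ is terminal, the corresponding valuation is that of a prime divisor of $N$. By Proposition 1 the image of this divisor meets $P^\circ$. So every prime divisor of $M_k$ meets $M$. ∎

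*Proof of Theorem 2.* By Proposition 7 we have $\pi_1(M_k)=G$. The blocks have cardinalities $k-4$ and $3k$. By Lemma 1 and Proposition 2, the group $G$ is trivial for odd $k$, and has order at most two for even $k$.

Let $k$ be even, set $e=k-4$, and fix $x\in S$. For $\mathcal F\in M_k$ we have $H^0(\mathcal F)=H^2(\mathcal F)=0$ and $\dim H^1(\mathcal F)=e$. Scalars act trivially on the line
$$\lambda_{\mathcal F}=\det H^1(\mathcal F)^{-1}\otimes(\det\mathcal F_x)^{e/2},$$
so these lines form a line bundle $\lambda$ on $M_k$. Having fixed a symplectic form on $S$, we get from Serre duality a perfect pairing
$$H^1(\mathcal F)\otimes H^1(\mathcal F)\to H^2(\det\mathcal F)=\det\mathcal F_x ,$$
which is natural in families. Its determinant trivializes $\lambda^2$.

Now $\lambda$ is the determinant line bundle of the class $[\mathcal O_S]+\frac e2[\mathcal O_x]$. By (5), the transform of this class has rank zero and first Chern class $-\sigma+\frac e2f=-c_s$. Hence the restriction of $\lambda$ to a smooth fibre of $M\to P$ is the $2$-torsion point given by the block of $s$. This point is nonzero, because $0<e<2g+2$. So $\lambda$ has order exactly two and defines a connected étale double covering of $M_k$. ∎

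*Proof of Theorem 3.* By Theorem 2 and Proposition 2, the group $G=\mathbb Z/2$ is generated by $\gamma_0$. So Proposition 4 applies, and gives a variety $X_k$ of dimension $2g=4k-6$. By Proposition 7, $\widetilde M$ is a big open subset both of $X_k$ and of the universal covering of $M_k$. For $k\ge8$ assumption A3 holds, and Proposition 5 gives $b_2(X_k)=22$. ∎

### 4.3. Branch curves with a prescribed number of nodes

We denote by $s_0$ a section of $\mathbb F_n$ with $s_0^2=-n$, so that $-2K=4s_0+(2n+4)\varphi$.

**Lemma 3.** *For every $j$ with $1\le j\le16$ there are a surface $F$ and a curve $\Gamma$ with $j$ nodes such that A1, A2 and A3 hold for infinitely many classes $\ell$.*

*Proof.* We take $\ell=s_0+m\varphi$ with $m$ large and of suitable parity. The components of $\Gamma$ are general members of the classes listed below. Apart from the negative section, all these classes are base point free with irreducible general member. So A1 follows from Bertini's theorem. In each case $\Gamma$ is connected and A3 holds for large $m$, and it remains to check the parity conditions in A2.

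*The case $1\le j\le10$.* We take $\Gamma=s+\Gamma'$, where $s$ is a section with $s^2=j-4$ and $\Gamma'\in|-2K-s|$.

- If $j\le4$, we let $F=\mathbb F_{4-j}$ and $s=s_0$. Then $\Gamma'\cdot s_0=j$.
- If $j\ge5$, we write $j-4=2a-n$ with $n\in\{0,1\}$ and $1\le a\le3$, and let $F=\mathbb F_n$ and $s\in|s_0+a\varphi|$. Then $\Gamma'\cdot s_0=4-n-a\ge0$.

In both cases $\Gamma'$ is nef and big, and $s\cdot\Gamma'=s^2+4=j$. We choose $m$ so that $s\cdot\ell$ is even. Then $\Theta=s$ meets all the requirements of A2.

*The case $j=11$.* On $\mathbb F_1$ we take two curves of class $s_0+2\varphi$ and one of class $2s_0+2\varphi$. There are $3+4+4=11$ nodes. For odd $m$ every component is even, and A2 follows.

*The case $j=12$.* On $\mathbb F_0$ we take four curves of class $s_0+\varphi$. Again, for odd $m$ every component is even.

*The case $j=12+r$, with $1\le r\le4$.* On $\mathbb F_0$ we take $r$ fibres, $r$ curves of class $s_0$ and $4-r$ curves of class $s_0+\varphi$. There are $4r+3(4-r)=j$ nodes. Let $m$ be even. Each curve of class $s_0$ is then even and has degree one on $\varphi$. The other four components have odd degree with respect to $\ell$, so the sum of any two of them is even. Hence any two components are separated by an even $\Theta$, and A2 holds. ∎

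*Proof of Theorem 1.* The case $b=22$ is Theorem 3. For $6\le b\le21$ we apply Lemma 3 with $j=22-b$, and choose the $D_i$ as in Proposition 6. Propositions 4 and 5 then give the required variety, of dimension $2(\ell^2+1)$. ∎

**Final remarks.** The second Betti number is invariant under birational maps and locally trivial deformations of $\mathbb Q$-factorial terminal symplectic varieties. So for $b\ne7,8$ our varieties cannot be obtained by these operations from the known hyperkähler manifolds, nor from the varieties of [12, 18].

We have not described the singular locus of $X$, and we make no claim about smooth examples. Engel and Marquand [5] report an argument, which they do not present as a complete proof, that every hyperkähler manifold with $b_2\ge5$ is of known type. Nor does our construction reach dimension four, where the Betti numbers of symplectic orbifolds are bounded in [6] and the gaps recorded in [2] remain.
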